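\documentclass{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\negl}{O(\ell^{-\infty})}

\begin{document}
\title{On the Dyson gas on a polygon and the determinant of the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a polygon in $\mathbb C$, not necessarily convex, with straight or analytic sides, and let $Z_n$ be the partition function of $n$ logarithmic charges confined to $\partial P$ at an arbitrary inverse temperature $\beta>0$. We prove that the expansion of $\log Z_n$ has a constant term and we find its dependence on the shape of $P$. Up to a sum of universal functions of the individual angles, this term is a Hadamard finite part of the Wiegmann-Zabrodin free energy. For straight sides we express it through the $\zeta$-regularized determinant of the Dirichlet Laplacian in $P$. The result is a strong Szeg\H{o} theorem for curves with corners; it contains a central limit theorem for the gas.
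\end{abstract}

\maketitle

\section{Introduction}
The determinants of the Laplacians of plane domains are expected to govern the finite part of the free energy of many two-dimensional systems. Wiegmann and Zabrodin \cite{WZ} came to their variational formula for the determinant while studying one such system, the Dyson gas of $n$ charges on a smooth closed contour. They argued that the constant term of its free energy is a Dirichlet integral plus a combination of the logarithms of the determinants of the two complementary domains; this combination is a multiple of the Loewner energy \cite{Wa}. The prediction is a theorem of Johansson \cite{J22} for $\beta=2$ and of Courteaut and Johansson \cite{CJ} for all $\beta$ and $C^{12+\epsilon}$ contours. Smooth arcs and external potentials are treated in \cite{CJV}, \cite{JW}.

For polygons, the spectral side of this correspondence is now understood. Aurell and Salomonson \cite{AS} proposed an explicit expression for the determinant, Kokotov and Korikov \cite{KK} obtained the polygon counterpart of the Wiegmann-Zabrodin variational formula, and Kalvin \cite{Ka} recently proved the expression of \cite{AS}. On the side of the gas, the formula for smooth contours loses its meaning, since both of its terms are infinite. Johansson and Viklund \cite{JV} found the rates at which these terms diverge along the equipotentials and conjectured that the free energy contains $\log n$ with the corresponding coefficient (\cite{JV}, Section 1.3). They proved an analogous logarithmic asymptotics for the gas filling the domain at $\beta=2$, and asked whether a constant term exists in that model and how it is related to determinants.

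The coefficient of $\log n$ sees only the angles. The shape of the polygon, and with it the determinant, can appear only in the constant term, and this term is our subject. We show that for the gas on the boundary it exists at every temperature, that the vertices enter it through additive universal constants, and that what remains is the regularized Wiegmann-Zabrodin expression. The coefficient of $\log n$ comes out as conjectured in \cite{JV}.

In the smooth case one uses Johansson's change of variables \cite{J88}, which moves each particle by about one spacing. Near a vertex such a move changes the energy by a quantity of order one, and the gas there is not Gaussian. We therefore move the microscopic neighborhoods of the vertices together with the particles. This represents the partition function as a Gaussian average of an unknown function of the displacements of the vertices. Another Gaussian average of the same function can be computed from the Pr\"ufer phases of the circular ensemble \cite{KN}, \cite{KS}, and analytic continuation in the covariance leads from one average to the other.

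We have no closed expression for the universal constants. They cancel when two polygons with the same angles are compared. Cusps and the case $\beta=\infty$ are not considered.

\section{Dyson gas and formulation of the main result}
\subsection*{Partition function and conformal maps.}
Let $P$ be a bounded Jordan domain whose boundary consists of finitely many arcs, regular and analytic up to their ends. Let $x_1,\dots,x_m$ be the vertices and $\pi\alpha_p$, $0<\alpha_p<2$, the interior angles; put $\gamma_p=2-\alpha_p$. For $\beta>0$ and a real $f\in C^\infty(\mathbb C)$, set
\[
Z_n(P,f)=\int_{(\partial P)^n}\prod_{i<j}|y_i-y_j|^\beta\prod_{j=1}^ne^{f(y_j)}|dy_j|.
\]
For the unit disk and $f=0$ this equals $Z_n^0=(2\pi)^n\Gamma(1+\beta n/2)\Gamma(1+\beta/2)^{-n}$. A dilation by $c$ multiplies $Z_n$ by $c^{n+\beta n(n-1)/2}$, so we assume that $P$ has capacity one.

Let $\phi(z)=z+O(1)$ map $\{|z|>1\}$ conformally onto the exterior of $P$, let $x_p=\phi(z_p)$, $z_p=e^{i\theta_p}$, and let $\omega=\phi_*(d\theta/2\pi)$ be the equilibrium measure. Let $F$ be a Riemann map of the unit disk onto $P$. By Lehman's theorem \cite{Le}, for some $\delta>0$,
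\begin{equation}\label{lehman}
\phi(z)-x_p=A_p(z-z_p)^{\gamma_p}\big(1+O(|z-z_p|^\delta)\big),\qquad a_p:=|A_p|>0,
\end{equation}
and this expansion can be differentiated any number of times. The same holds for $F$ with the exponents $\alpha_p$.

Put $\sigma=\log|(F^{-1})'|$ in $P$ and $\sigma=\log|(\phi^{-1})'|$ outside. Let $V$ be the function harmonic in $\overline{\mathbb C}\setminus\partial P$, of at most logarithmic growth at the vertices, with boundary values
\[
V=f+(1-\beta/2)\log|\phi'\circ\phi^{-1}|
\]
from both sides. The Dirichlet integrals of $\sigma$ and $V$ over $\mathbb C\setminus\partial P$ diverge logarithmically. As in \cite{KK}, $\mathscr H$ denotes the Hadamard regularization: one removes the disks $|x-x_p|<\epsilon$, subtracts the multiple of $\log\epsilon$ and lets $\epsilon\to0$. Set
\begin{equation}\label{loewner}
I(P)=\frac1\pi\,\mathscr H\!\!\int|\nabla\sigma|^2+4\log\frac{|F'(0)|}{|\phi'(\infty)|}.
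\end{equation}
For a smooth boundary this is the Loewner energy; the regularization was suggested in \cite{JV}, Section 1.2.

\subsection*{The main result: the constant term of the free energy.}
Introduce the function
\[
\mathscr A_\beta(\alpha)=\frac{(1-\alpha)^2}{12\alpha}+\frac{(2-\beta)^2}{8\beta}\,\frac{(1-\alpha)^2}{2-\alpha}.
\]
\begin{theorem}\label{main}
For each $\beta>0$ there is a function $\mathscr C_\beta:(0,2)\to\mathbb R$ such that, for all $P$ and $f$ as above,
\begin{equation}\label{mainformula}
\log\frac{Z_n(P,f)}{Z_n^0}=n\int f\,d\omega+\sum_{p=1}^m\Big[\mathscr A_\beta(\alpha_p)\log\frac{n}{a_p^{1/\gamma_p}}+\mathscr C_\beta(\alpha_p)\Big]+\frac{I(P)}{24}+\frac1{4\pi\beta}\,\mathscr H\!\!\int|\nabla V|^2+o(1)
\end{equation}
as $n\to\infty$.
\end{theorem}

Let $\Delta_{D,P}$ be the Friedrichs Dirichlet Laplacian in $P$.

\begin{theorem}\label{poly}
For each $\beta>0$ there is a function $\tilde{\mathscr C}_\beta$ such that, whenever the sides of $P$ are straight,
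\begin{align*}
\log\frac{Z_n(P,f)}{Z_n^0}={}&n\int f\,d\omega+\sum_p\big[\mathscr A_\beta(\alpha_p)\log n+\tilde{\mathscr C}_\beta(\alpha_p)\big]-\frac12\log\det\Delta_{D,P}+\frac1{4\pi\beta}\,\mathscr H\!\!\int|\nabla V|^2\\
&-\sum_{p\ne q}(1-\alpha_p)(1-\alpha_q)\Big[\frac1{24\alpha_p}+\frac{(2-\beta)^2(1-\alpha_p)}{8\beta\gamma_p^2}\Big]\log|z_p-z_q|+o(1).
\end{align*}
\end{theorem}
Here and below $p\neq q$ runs over ordered pairs. For $\beta=2$ and $f=0$ one has $V=0$, and $Z_n/n!$ is a Gram determinant, so that
\[
\det\Big(\frac1{2\pi}\int_{\partial P}y^i\,\overline y^{\,j}|dy|\Big)_{i,j=0}^{n-1}\sim\frac{\prod_pe^{\tilde{\mathscr C}_2(\alpha_p)}\,n^{(1-\alpha_p)^2/(12\alpha_p)}}{\sqrt{\det\Delta_{D,P}}}\prod_{p\ne q}|z_p-z_q|^{-\frac{(1-\alpha_p)(1-\alpha_q)}{24\alpha_p}}.
\]

\begin{rem}
Write $V=V^f+V^0$, where $V^0$ corresponds to $f=0$. Applying {\rm(\ref{mainformula})} to the real multiples of $f$, one sees that $\sum_jf(y_j)-n\int f\,d\omega$ converges in law to the normal variable with mean $(2\pi\beta)^{-1}\int\nabla V^f\cdot\nabla V^0$ and variance $(2\pi\beta)^{-1}\int|\nabla V^f|^2$. Both integrals converge absolutely.
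\end{rem}

In Section \ref{circle} we state a comparison between the gas and a Gaussian field and construct a local model of a vertex. Section \ref{moments} contains the a priori estimates. The partition function of the local models is factorized in Section \ref{micro}, and the comparison is proved in Section \ref{shift}. In Section \ref{equi} we evaluate the Gaussian side and obtain both theorems.

\section{Passing to the circle}\label{circle}
\subsection*{The counting function and its Gaussian counterpart.}
Functions $h,v$ on $\mathbb T=\mathbb R/2\pi\mathbb Z$ are taken modulo constants, $\osc h=\sup h-\inf h$, and $\|\cdot\|_1$ is the $L^1$-norm. Put
\[
\langle h,v\rangle=-\beta\iint\log|e^{i\theta}-e^{i\theta'}|\,dh(\theta)\,dv(\theta')=\pi\beta\int h\,|\partial|v\,d\theta,\qquad\|v\|^2=\langle v,v\rangle,
\]
where $|\partial|e^{ij\theta}=|j|e^{ij\theta}$. With a symmetric kernel $G$ we associate
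\[
Q_G(h,v)=\beta\iint G\,dh\,dv,\qquad U_G(h)=\tfrac12Q_G(h,h)+\big(1-\tfrac\beta2\big)\int G(\theta,\theta)\,dh(\theta).
\]
Let $\vartheta_1,\dots,\vartheta_n$ be the particles of the circular $\beta$-ensemble, i.e.\ of the gas on the unit circle, and define $h_n$ by $dh_n=\sum_j\delta_{\vartheta_j}-n\,d\theta/2\pi$. The Grunsky kernel
\[
G_P(\theta,\theta')=\log\Big|\frac{\phi(e^{i\theta})-\phi(e^{i\theta'})}{e^{i\theta}-e^{i\theta'}}\Big|
\]
has zero mean in each variable and on the diagonal. Therefore the substitution $y_j=\phi(e^{i\vartheta_j})$ gives
\begin{equation}\label{reduction}
\frac{Z_n(P,f)}{Z_n^0}=e^{n\int f d\omega}\,\E e^{U(h_n)},\qquad U(h):=U_{G_P}(h)+\int f(\phi(e^{i\theta}))\,dh(\theta).
\end{equation}

Let $\hh$ be the centered Gaussian field on $\mathbb T$ with Cameron-Martin norm $\|\cdot\|$ and let $\hh_n=e^{-|\partial|/n}\hh$. Let $P_n$ be the interior of the equipotential $\phi(\{|z|=e^{1/n}\})$, and let $V_n$ be the continuous function equal to $V$ outside $P_n$ and harmonic in $P_n$. Then
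\begin{equation}\label{gauss}
\log\E e^{U(\hh_n)}=\frac{I(P_n)}{24}+\frac1{4\pi\beta}\int|\nabla V_n|^2 .
\end{equation}
Indeed, the Poisson operator $e^{-|\partial|/n}$ turns $G_P$ into the Grunsky kernel of $P_n$ and the linear part of $U$ into $\int V(\phi(e^{1/n+i\theta}))\,d\hh$. The eigenvalues of the resulting form $Q$ are plus and minus the singular values of the Grunsky operator $B$ of $P_n$, and $-12\log\det(1-BB^*)=I(P_n)$ by \cite{TT}, \cite{Wa}. The form $\|v\|^2-Q(v,v)$ is $\beta$ times the logarithmic energy of the charge $dv$ placed on $\partial P_n$, so completing the square produces the Dirichlet integral (cf.\ \cite{CJ}, Proposition 1.2).

Sections \ref{moments}--\ref{shift} are devoted to the following statement.
\begin{prop}\label{compare}
There is a function $c_\beta$ on $(0,2)$ such that, for all $P$ and $f$,
\[
\lim_{n\to\infty}\big[\log\E e^{U(h_n)}-\log\E e^{U(\hh_n)}\big]=\sum_pc_\beta(\alpha_p).
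\]
\end{prop}

Let $\ell$ be a large integer with $2^\ell\le n\le2^{\ell+1}$ and put
\[
L=\log^5\ell,\qquad\Lambda=e^L,\qquad\varepsilon=\Lambda/n .
\]
Positive constants $c,C$ do not depend on $n$, and $\negl$ means $O(\ell^{-A})$ for every $A$. Thus $\Lambda^{-c}=\negl$, while $\exp(L^C)=n^{o(1)}$. We fix an even $\chi\in C_c^\infty(-1,1)$, $0\le\chi\le1$, equal to one on $[-\frac12,\frac12]$.

\subsection*{Model of a vertex.}
Let $g_\gamma(u,u')=\log|(u^\gamma-u'^\gamma)/(u-u')|$. For real $x,y$, put $u=x/(x+i)$, $u'=y/(y+i)$ and
\[
K(x,y)=g_\gamma(u,u')-g_\gamma(u,1)-g_\gamma(1,u')+g_\gamma(1,1).
\]
The function $u^\gamma$ maps the upper half-plane conformally onto a domain bounded by a quasicircle. The strong Grunsky inequality (\cite{Po}, Section 9.4) says that such a map changes the logarithmic energy of a boundary charge of zero mass by at most a fraction $\kappa<1$ of this energy. Hence $|Q_K(v,v)|\le\kappa\|v\|^2$ on the line, where the norm is defined with $\log|x-y|$. Set
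\[
K_\gamma(x,y)=\chi(x)\chi(y)K(rx,ry).
\]
We fix $r=r(\gamma)$ so large that $K_\gamma$ obeys the same inequality with some $\kappa<1$. This is possible. Indeed, the norm is M\"obius invariant, and on the circle traced by $u$ the cut-off removes an arc shrinking to $u=1$. Near this point $K$ is a smooth function of $u$ with values in $H^{1/2}$, it is jointly smooth near $(1,1)$, and it vanishes if $u=1$ or $u'=1$. So the removed part tends to zero in $H^{1/2}\otimes H^{1/2}$, which is the Hilbert-Schmidt norm of the form.

For $t\in\mathbb R^m$, $|t|\le\Lambda$, we place the models at the \emph{centers} $\theta_p^t=\theta_p+t_p/n$:
\[
G_t(\theta,\theta')=\sum_pK_{\gamma_p}\Big(\frac{\theta-\theta_p^t}\varepsilon,\frac{\theta'-\theta_p^t}\varepsilon\Big),\qquad U_t=U_{G_t}.
\]
The arcs of radius $2\varepsilon$ about the centers are called \emph{windows}. The distances from $\theta,\theta'$ to the set of centers are denoted by $d,d'$.

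\begin{lemma}\label{kernels}
There are $\delta,\kappa\in(0,1)$ with the following properties for large $n$. Let $G=G_t$, or let $G=G_P$ {\rm(}then $t=0$, and $\varepsilon$ is replaced by $1$ in {\rm(\ref{G2}))}. Then
\begin{gather}
|Q_G(v,v)|\le\kappa\|v\|^2,\label{G0}\\
|\partial_\theta^i\partial_{\theta'}^jG|\le C_{ij}\,d^{-i}d'^{-j}\Big(\frac d{d+|\theta-\theta'|}\Big)^\delta\qquad(i\ge1,\ j\ge0),\label{G1}\\
G(\theta^t_p+x,\theta^t_p+y)=g_{\gamma_p}(x,y)+{\rm const}+O\big((|x|+|y|)^\delta\varepsilon^{-\delta}\big)\qquad(|x|,|y|\le c\varepsilon).\label{G2}
\end{gather}
In {\rm(\ref{G2})}, $\arg x,\arg y\in\{0,\pi\}$, the constant may depend on $\varepsilon$, and the remainder keeps its bound under any powers of $x\partial_x$, $y\partial_y$. Moreover,
\begin{equation}\label{D}
D(h):=U(h)-U_0(h)=\frac12\iint\mathsf k(\theta,\theta')h(\theta)h(\theta')\,d\theta\,d\theta'+\int\mathsf b\,h\,d\theta,
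\end{equation}
where $\mathsf k$ and $\mathsf b$ have zero mean in each variable and, with $\varpi=\min(1,d/\varepsilon)^\delta$,
\begin{equation}\label{G3}
|\partial_\theta^i\partial_{\theta'}^j\mathsf k|\le C_{ij}\,\varpi(\theta)\varpi(\theta')\,d^{-1-i}d'^{-1-j},\qquad|\mathsf b^{(i)}|\le C_i\,\varpi\,d^{-1-i}.
\end{equation}
\end{lemma}
\begin{proof}
For $G_P$, (\ref{G0}) is the strong Grunsky inequality. For $G_t$, note that $\|v\|^2/\pi\beta$ is the Dirichlet integral of the harmonic extension of $v$ to the half-cylinder. Take disjoint half-disks of fixed radius about the centers. In each of them, some dyadic half-annulus outside the window carries a fraction $O(1/|\log\varepsilon|)$ of the energy. Cutting the extension off to its mean value on this half-annulus, we get a function on the half-plane which equals $v$ on the window and whose energy is at most $1+o(1)$ times the energy in the half-disk. It remains to apply the inequality for $K_{\gamma_p}$ and sum over $p$.

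Estimates (\ref{G1}), (\ref{G2}) need a comment only if both points are near the same center. Write $\Phi(x)=\phi(e^{i(\theta_p+x)})-x_p$. By (\ref{lehman}), as $s\to0$ the functions $s^{-\gamma_p}\Phi(sx)$ converge at the rate $s^\delta$, with all derivatives on compact subsets of $\mathbb R\setminus0$, to the power map, which is an injective immersion there. This covers the region $|x|\asymp|y|$. If $|x|\le c|y|$, write
\[
G_P=\log\Big|\frac{\Phi(y)}y\Big|+\log\Big|1-\frac{\Phi(x)}{\Phi(y)}\Big|-\log\Big|1-\frac xy\Big|+\text{a smooth function}
\]
and differentiate (\ref{lehman}). The same argument applies to $K_\gamma$.

For $d<c\varepsilon$, use (\ref{G1}) when $d+|\theta-\theta'|\ge\sqrt{d\varepsilon}$ and (\ref{G2}) otherwise. This gives
\[
|\partial_\theta^i\partial_{\theta'}^j(G_P-G_0)|\le C_{ij}\,d^{-i}d'^{-j}\min(1,d/\varepsilon)^{\delta/2}\qquad(i\ge1),
\]
and symmetrically for $j\ge1$. In particular $G_P-G_0$ is continuous on $\mathbb T^2$. Integration by parts yields (\ref{D}), and (\ref{G3}) follows with a smaller $\delta$.
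\end{proof}

\section{Estimating exponential moments}\label{moments}
\subsection*{Pr\"ufer phases.}
We recall two known facts. Let $\xi_0,\xi_1,\dots$ be independent rotation invariant variables in the unit disk, with $|\xi_j|^2$ distributed as ${\rm Beta}(1,\beta(j+1)/2)$, and let $\eta$ be an independent uniform angle. Put
\begin{equation}\label{prufer}
\psi_0(\theta)=\theta,\qquad\psi_{j+1}(\theta)=\psi_j(\theta)+\theta-2\Im\log\big(1-\xi_je^{i\psi_j(\theta)}\big).
\end{equation}
First, the $\psi_j$ are increasing, and the solutions of $\psi_{n-1}(\theta)\in\eta+2\pi\mathbb Z$ form the circular $\beta$-ensemble \cite{KN}, \cite{KS}. Second, $\psi_j(\theta)-(j+1)\theta=-2\Im\log\Phi_j^*(e^{i\theta})$, where $\Phi_j^*$ are the reversed orthogonal polynomials. Inside the disk $\log\Phi_j^*(z)$ is a uniformly integrable martingale converging to $\sqrt{2/\beta}\sum_{i\ge1}\mathsf g_iz^i/\sqrt i$, with independent standard complex Gaussian $\mathsf g_i$ (\cite{CMN}, Section 3; see also \cite{CN}).

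Thus $\tilde h=(\psi_{n-1}-n\theta)/2\pi$ is a conditional expectation of $\hh$, and $h_n$ differs from it by a fractional part. By Jensen's inequality,
\begin{equation}\label{domination}
\osc(h_n-\tilde h)\le1,\qquad\E\Psi(\tilde h)\le\E\Psi(\hh)
\end{equation}
for every convex lower semicontinuous $\Psi\ge0$ on $H^{-1}(\mathbb T)$. In particular, for a Lipschitz $u$,
\begin{equation}\label{subgauss}
\PP\Big(\int u\,dh_n>\|u'\|_1+\lambda\Big)\le e^{-c\lambda^2/\|u\|^2}.
\end{equation}

\subsection*{A priori bounds.}
Let $\Xi$ be the largest oscillation of $h$ on a window and let $\rho/n$ be the least distance from a particle to a center.

\begin{lemma}\label{apriori}
Let $|t|\le\Lambda$ and $\lambda\ge0$.

{\rm(i)} For every configuration of particles, $|U_t|\le C(L+\log^+(1/\rho))^2(1+\Xi)^2$. For $h=h_n$,
\[
\E e^{U_t}\ge e^{-CL^5},\qquad\E[e^{U_t};\,\Xi\ge\lambda]\le e^{CL^5-c\lambda^2/L},\qquad\E[e^{U_t};\,\rho\le e^{-\lambda}]\le e^{CL^5-c\lambda}.
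\]

{\rm(ii)} For $W=U$ or $U_t$, and $h=h_n$ or $\hh_n$,
\[
\E e^{W}\ge e^{-C\ell^5},\qquad\E[e^{W};\,\osc h\ge\lambda]\le e^{C\ell^5-c\lambda^2/\ell}.
\]
For $h=\hh_n$, also $\E e^{qW}\le e^{C\ell^5}$ with some $q>1$.
\end{lemma}
\begin{proof}
(i) Put $G=G_t$, $\tau'=e^{-L}/n$ and $\tau=\tau'\Lambda^{-3/\delta}$. Let $N_0$ be the number of particles within $\tau'$ of the centers. Then
\begin{equation}\label{tails}
\PP(\Xi\ge\lambda)\le e^{CL-c\lambda^2/L},\qquad\PP(N_0>3m+\lambda)\le e^{-cL\lambda^2}.
\end{equation}
For the first bound, squeeze the indicator of a subarc of a window between trapezoids with nodes on a grid of step $1/n$, and use (\ref{subgauss}). There are $O(\Lambda^2)$ trapezoids, each with $\|u\|^2\le CL$. For the second, take $u=1$ for $d\le\tau'$, $u=0$ for $d\ge1/n$, and $u$ linear in $\log d$ in between; then $\|u\|^2\le C/L$.

We remove the singularity of $G$ by passing, in effect, to the arc length near the vertices. Let $\mathfrak s$ be the homeomorphism of $\mathbb T$ which is the identity for $d\ge\tau$ and is given by $x\mapsto\tau|x/\tau|^{1/\gamma_p}\operatorname{sign}x$ in the coordinate $x=\theta-\theta_p^t$. Substitute $\mathfrak s(\vartheta_j)$ for $\vartheta_j$ in the expectations. Then $U_t$ is replaced by a function $\tilde U$ which includes the change of the density. If one expands $dh$ into particles and background, the particle-particle terms of $\tilde U$, the diagonal ones included, have the kernel
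\[
\tilde G(\theta,\theta')=G(\mathfrak s\theta,\mathfrak s\theta')+\log\Big|\frac{e^{i\mathfrak s\theta}-e^{i\mathfrak s\theta'}}{e^{i\theta}-e^{i\theta'}}\Big|,
\]
and the particle-background terms have the kernel $G(\mathfrak s\theta,\theta')$.

Let $\chi_\tau$ be the probability density proportional to $\chi(\cdot/\tau)$, let $h^\tau=h*\chi_\tau*\chi_\tau$, and let $G^\tau$ be $G$ mollified in the same way in each variable. We claim that
\[
|\tilde G-G^\tau|\le C\tau^\delta(\tau+d+d')^{-\delta}.
\]
If both points are within $10\tau$ of the same center, both kernels equal ${\rm const}+(\gamma_p-1)\log\tau+O(1)$ by (\ref{G2}), because $x\mapsto\tau^{1-\gamma_p}(\mathfrak sx)^{\gamma_p}$ is uniformly bi-Lipschitz there. Otherwise the claim follows by integrating (\ref{G1}). The same reasoning applies to the mollified diagonal and, after integration in $\theta'$, to the background terms. The windows contain $O(\Lambda+\Xi)$ particles, so
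\begin{equation}\label{mollify}
|\tilde U-U_t(h^\tau)|\le CN_0^2+C\Lambda^{-3}(\Lambda+\Xi)^2.
\end{equation}

On each window, let $H$ be $h*\chi_\tau$ minus its value at the center. Let $d\mu=d\theta/(d+\tau)$ on the windows; its mass is $O(L)$. Integrating by parts and using (\ref{G1}), (\ref{G2}), we get
\begin{equation}\label{bounded}
U_t(h^\tau)=\iint k_1(\theta,\theta')H(\theta)H(\theta')\,d\mu\,d\mu+\int b_1H\,d\mu,\qquad|k_1|,|b_1|\le C.
\end{equation}
Formulas (\ref{mollify}) and (\ref{bounded}), with $\tau'$ replaced by $\min(e^{-L},\rho/2)/n$, give the pointwise bound on $|U_t|$, since then $N_0=0$ and $\tilde U=U_t$. With probability at least $1/2$ one has $\Xi\le CL$ and $\rho\ge e^{-L}$, which gives the lower bound.

The functional $h\mapsto H(\theta)$ has norm $O(\sqrt L)$ with respect to $\|\cdot\|$. So the form $Q_G(h^\tau,h^\tau)$ has trace norm $O(L^3)$ by (\ref{bounded}), and operator norm at most $\kappa$ by (\ref{G0}). Let $Q^+$ be its positive part. By (\ref{domination}) and (\ref{bounded}),
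\[
U_t(h_n^\tau)\le\tfrac12Q^+(\tilde h,\tilde h)+CL\int|\tilde H|\,d\mu+CL^2,
\]
where $\tilde H$ corresponds to $\tilde h$. The right-hand side is convex in $\tilde h$, so in its exponential moments $\tilde h$ may be replaced by $\hh$. For $\hh$ we have $\E e^{qQ^+/2}\le e^{CL^3}$ when $q<1/\kappa$ and, for every fixed $A$,
\[
\E e^{AL\int|H|d\mu}\le\sup_\theta\E e^{CL^2|H(\theta)|}\le e^{C'L^5}.
\]
Together with (\ref{tails}), (\ref{mollify}) and H\"older's inequality, this yields $\E e^{q\tilde U}\le e^{CL^5}$ for some $q>1$. The substitution $\mathfrak s$ changes $\Xi$ by less than one. It turns $\{\rho\le e^{-\lambda}\}$ into an event of probability at most $e^{CL-c\lambda}$, since the mean density of particles is constant. H\"older's inequality now gives both upper bounds.

(ii) Repeat the argument with $\mathbb T$ as the only window and with $\log n$, $n$ in place of $L$, $\Lambda$. The term containing $f$ is $O(\osc h)$. For $\hh_n$ no substitution is needed. The first bound in (\ref{tails}) is the usual bound for a smooth Gaussian process, and (\ref{mollify}) is replaced by $|W(h)-W(h^\tau)|\le C\tau(1+\sup|h''|)^2$ with $\tau=n^{-10}$. The rest is unchanged, since the covariance of $\hh_n$ is dominated by that of $\hh$.
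\end{proof}

\section{Microscopic contributions of vertices}\label{micro}
\begin{lemma}\label{factor}
There are positive numbers $w_\ell(\alpha)$, $\mathfrak w_\ell(\alpha)$, depending only on $\ell,\alpha,\beta$, such that, uniformly in $2^\ell\le n\le2^{\ell+1}$ and $|t|\le\Lambda$,
\[
\E e^{U_t(h_n)}=(1+\negl)\prod_pw_\ell(\alpha_p),\qquad\E e^{U_0(\hh_n)}=(1+\negl)\prod_p\mathfrak w_\ell(\alpha_p).
\]
\end{lemma}
In the coordinate $y=n(\theta-\theta_p^t)$, the $p$-th summand of $U_t$ has the kernel $K_{\gamma_p}(y/\Lambda,y'/\Lambda)$, and the background is $dy/2\pi$. Thus it depends on $n$ only through $\ell$. We prove the lemma in four steps.

\subsection*{Reduction to occupation numbers.}
Divide $[-2\Lambda,2\Lambda]$ into $J=2\lceil\exp L^{21}\rceil$ equal cells by nodes $y_\nu$, with $y_0=0$. In each window, move every particle to the midpoint of its cell. Let $W_p$ be the exponential of the $p$-th summand of $U_t$ for the moved configuration if this configuration satisfies $\Xi\le L^4$ and $\rho\ge e^{-L^6}$ in the $p$-th window. Otherwise let $W_p=0$.

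If all $W_p$ are nonzero, the move changes $U_t$ by $O(\Lambda^3e^{L^6}/J)$, in view of (\ref{G1}). The opposite event contributes at most $e^{-cL^6}$ to $\E e^{U_t}$, by Lemma \ref{apriori}(i). The same lemma therefore gives
\[
\E e^{U_t(h_n)}=(1+\negl)\,\E\prod_pW_p\ge e^{-CL^5},\qquad0\le W_p\le e^{CL^{20}}.
\]
It now suffices to show that the joint law of the occupation numbers of the cells is within $O(1/J)$, in total variation, of a product over the windows of a law depending only on $\ell$ and $\beta$.

\subsection*{Diffusion approximation.}
We use a quantitative form, for several base points, of the diffusion limit of \cite{KS} (see also \cite{VV}). Put
\[
\Psi_j^{p,\nu}=\psi_j(\theta_p^t+y_\nu/n)-(j+1)\theta_p^t.
\]
The occupation numbers are the differences in $\nu$ of the integer parts of $(\Psi_{n-1}^{p,\nu}+n\theta_p^t-\eta)/2\pi$. Take a function of them bounded by one, regard it for fixed $\eta$ as a function of $\Psi_{n-1}$, and mollify it at the scale $J^{-2}$. Call the result $\mathcal G$. Since $\eta$ is uniform, the mollification changes the expectation by $O(1/J)$.

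By (\ref{prufer}), given the past, the increments of $\Psi_j$ have means $y_\nu/n$, centered third absolute moments $O(j^{-3/2})$, and covariances
\begin{equation}\label{cov}
\frac4{\beta j}\cos\big(\Psi_j^{p,\nu}-\Psi_j^{q,\nu'}+(j+1)(\theta_p^t-\theta_q^t)\big)+O(j^{-3/2}).
\end{equation}
Let $s_1=\exp(-L^{22})$ and $j_0=\lceil s_1^2n\rceil$. Let $B_p$ be independent standard planar Brownian motions, and consider
\begin{equation}\label{sde}
d\Theta^{p,\nu}=y_\nu\,ds+\frac2{\sqrt{\beta s}}\,\Im\big(e^{i\Theta^{p,\nu}}dB_p\big),\qquad\Theta_{j_0/n}=\Psi_{j_0}.
\end{equation}
Each coordinate solves a scalar equation. By Gronwall's inequality, the moments of its derivatives with respect to the initial value are $O(s_1^{-C})$. Hence the derivatives of any fixed order of $u(s,\cdot)=\E[\mathcal G(\Theta_1)\,|\,\Theta_s=\cdot\,]$ are bounded by $(J/s_1)^C=n^{o(1)}$ for $s\ge s_1^2$.

Expand $\E u((j+1)/n,\Psi_{j+1})-\E u(j/n,\Psi_j)$ by Taylor's formula and sum over $j_0\le j<n-1$. The backward Kolmogorov equation cancels the time derivative, the drift and the terms (\ref{cov}) with $p=q$. The total error is $n^{-1/2+o(1)}$. There remain $O(J^2)$ sums of the form
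\[
\sum_je^{ij(\theta_p^t-\theta_q^t)}c_j,\qquad p\ne q,\quad|c_j|\le n^{-1+o(1)},\quad|c_{j+1}-c_j|\le n^{-3/2+o(1)}.
\]
The centers are separated, so summation by parts bounds these sums by $n^{-1/2+o(1)}$. Thus $\E\mathcal G(\Psi_{n-1})=\E\mathcal G(\Theta_1)+O(1/J)$.

\subsection*{Forgetting the initial phases.}
The difference $\Psi_{j_0}^{p,\nu}-\Psi_{j_0}^{p,0}$ has the sign of $y_\nu$ and the mean $(j_0+1)y_\nu/n$. By the comparison theorem the sign persists under (\ref{sde}), whence $\E|\Theta_{s_1}^{p,\nu}-\Theta_{s_1}^{p,0}|\le C\Lambda s_1$. At the time $s_1$, replace each $\Theta^{p,\nu}$ by $\Theta^{p,0}$. The difference of two solutions of the same scalar equation is a martingale of constant sign. So the final values change by $O(\Lambda s_1)$ in the mean, and $\E\mathcal G(\Theta_1)$ changes by $O(J^3\Lambda s_1)=O(1/J)$.

The increments of the $\Theta^{p,0}$ between $j_0/n$ and $s_1$ are independent normal variables with variance $(4/\beta)L^{22}+o(1)$. Modulo $2\pi$, the $\Theta_{s_1}^{p,0}$ are therefore independent and uniform, up to $O(s_1^{2/\beta})=O(1/J)$ in total variation. For exactly uniform initial values the $m$ blocks of (\ref{sde}) are independent. By the rotation invariance of $B_p$, adding $n\theta_p^t-\eta$ to the $p$-th block then does not affect the law of the occupation numbers. This law depends only on $\beta$, $s_1$ and the nodes, and removing the mollification again costs $O(1/J)$. The first formula of Lemma \ref{factor} is proved.

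\subsection*{The Gaussian field.}
The covariance of $\hh_n$ is $-(\pi^2\beta)^{-1}\log|1-e^{-2/n+i(\theta-\theta')}|$. Hence the covariance operator of $(\partial_y\hh_n(\theta_p+y/n))_p$ in $L^2(-\Lambda,\Lambda)^m$ is $\mathsf C=\mathsf C_\infty^{\oplus m}+\mathsf E$, where $\mathsf C_\infty$ has the kernel $-(\pi^2\beta)^{-1}\partial_y\partial_{y'}\log|2-i(y-y')|$. The kernel of $\mathsf E$ is $O(n^{-2})$ with all derivatives, so its trace norm is $O(\Lambda^Cn^{-2})$. We have
\[
\E e^{U_0(\hh_n)}=\det(1-\mathsf{KC})^{-1/2}\exp\tfrac12\big(b,\mathsf C(1-\mathsf{KC})^{-1}b\big),
\]
where the block diagonal operator $\mathsf K$ and the vector $b$ represent the two parts of $U_0$ and have norms $O(\Lambda)$. By (\ref{G0}), $\|\mathsf C^{1/2}\mathsf{KC}^{1/2}\|\le\kappa$, so $\|(1-\mathsf{KC})^{-1}\|\le\Lambda^C$. Dropping $\mathsf E$ thus changes the expectation by a factor $1+O(\Lambda^Cn^{-2})$ and makes it a product over $p$. This proves the second formula.\qed

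\section{Shifting the gas together with the vertices}\label{shift}
We fix a large integer $k$. In this section multiplicative constants may depend on $k$, unless the contrary is stated.

\subsection*{The space of shifts.}
By (\ref{G0}), $a(h,v)=\langle h,v\rangle-Q_{G_0}(h,v)$ is a scalar product equivalent to $\langle\cdot,\cdot\rangle$; put $|v|^2=a(v,v)$. For smooth $v$ and $h$ of bounded variation, with no jumps at the centers,
\[
a(h,v)=\int h\,Av\,d\theta,\qquad Av=\pi\beta|\partial|v-\cK v.
\]
Here $\cK v$ has zero mean, vanishes outside the windows, and equals $\beta\int\partial_\theta\partial_{\theta'}G_0\,(v(\theta')-v(\theta_p))\,d\theta'$ in the $p$-th window. If $\osc v\le1$ and $|v'|\le N\le n$, then (\ref{G1}) gives $|\cK v|+d\,|(\cK v)'|\le Cd^{-1}\min(1,Nd)^\delta$. Therefore
\begin{equation}\label{K}
\|\cK v\|_1\le C\ell,\qquad\|\cK v(\cdot+y)-\cK v\|_1\le C(N|y|)^\delta\quad(N|y|\le1).
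\end{equation}

Given a finite-dimensional space $\cV$ of smooth functions, define $Y(h)\in\cV$ by
\[
a(Y(h),v)=a(h,v)-\big(1-\tfrac\beta2\big)\int G_0(\theta,\theta)\,dv\qquad(v\in\cV).
\]
Let $\cN$ be the standard Gaussian measure on $(\cV,a)$.

\begin{lemma}\label{space}
There are $s\in[\sqrt\Lambda/n,\varepsilon]$ and a space $\cV$ of dimension $O(\ell^2)$ with the following properties.

{\rm(a)} Each $v\in\cV$ is constant within $s/2$ of each $\theta_p$, and $\|v^{(j+1)}\|_1\le C\ell^5s^{-j}|v|$ for $j=0,1,2$.

{\rm(b)} For $v\in\cV$ there is $u$ with $\|Av-u\|_1=\negl|v|$, $\|u\|_1\le C\ell^2|v|$ and total variation at most $|v|/s$. Also, $|Y(h)|\le C\ell^6(1+\osc h)$.

{\rm(c)} There is a quadratic polynomial $\cP$ on $\cV$ such that
\begin{equation}\label{DP}
|D(h)-\cP(Y(h))|\le C\ell^{2-k}(1+\osc h)^2,\qquad|\cP(0)|\le C\ell^{12},\qquad|\nabla\cP(v)|\le C(\ell^6+|v|).
\end{equation}
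The probability measure $\cN_1$ proportional to $e^{\cP}\cN$ is Gaussian with mean $O(\ell^6)$, and its covariance lies between two positive constants independent of $k$.
\end{lemma}
\begin{proof}
Partition $\mathbb T$ into the $m$ arcs $\{d<\varepsilon\ell^{-k/\delta}\}$ and $O(\ell^2)$ arcs of length comparable to $d/\ell$. Let $\mathcal F$ be the space of functions of zero mean which are polynomials of degree less than $k$ on each arc. We solve $Av=u$ approximately for $u\in\mathcal F$; let $\|u\|_1=1$.

Let $\Pi_N$ be the convolution with the Jackson kernel of degree at most $N$. It is a contraction for $\|\cdot\|$ and $\|\cdot\|_1$, and $\|g-\Pi_Ng\|_1$ is bounded by a multiple of the $L^1$-modulus of continuity of $g$ at $1/N$. Put $j_*=\lceil\log^2\ell\rceil$, $R=e^{j_*}$, $N_j=R^{j+1}/\varepsilon$ and $s=1/N_{j_*+1}$. Then $ns\ge\sqrt\Lambda$, and both $R^{-\delta}$ and $\kappa^{j_*}$ are $\negl$. Define
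\[
u_0=\Pi_{N_0}u,\qquad v_j=(\pi\beta|\partial|)^{-1}u_j,\qquad u_{j+1}=\Pi_{N_{j+1}}\cK v_j\qquad(0\le j\le j_*).
\]
These are trigonometric polynomials of degree less than $n$. For such polynomials $\osc v_j\le C\sqrt\ell\,\|v_j\|$, $\|v_j\|\le C\sqrt\ell\,\|u_j\|_1$ and $\|v_j'\|_1\le C\ell\|u_j\|_1$. By (\ref{G0}), $\|v_{j+1}\|\le\kappa\|v_j\|$, so $\osc v_j\le C\ell\kappa^j$. Bernstein's inequality and (\ref{K}) give
\[
\|\cK v_j\|_1\le C\ell^2\kappa^j,\qquad\|u_{j+1}-\cK v_j\|_1\le C\ell\kappa^jR^{-\delta}.
\]
The variation of $u$ is at most $C\ell^{1+k/\delta}/\varepsilon$, so $\|u-u_0\|_1=\negl$. Hence the sum $v^\circ=\sum_{j\le j_*}v_j$ satisfies $\|Av^\circ-u\|_1=\negl$ and $\|(v^\circ)'\|_1\le C\ell^3$. Set
\[
v_u=v^\circ-\sum_p\chi\big((\theta-\theta_p)/s\big)\big(v^\circ-v^\circ(\theta_p)\big).
\]
The correction is supported in $\{d\le s\}$ and its $j$-th derivative is $O(\ell^3R^{-1}s^{-j})$. So still $\|Av_u-u\|_1=\negl$, and $\|v_u^{(j+1)}\|_1\le C\ell^3s^{-j}$. The map $u\mapsto v_u$ is linear; let $\cV$ be its image.

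By scaling and the equivalence of norms on polynomials, each arc supports a smooth $\zeta$ with $\sup|\zeta|\le1$, $\|\zeta\|\le C$ and $\int u\zeta\ge c\int_{\rm arc}|u|$. Testing $Av_u$ against the sum of these functions, we get $\|u\|_1\le C\ell^2|v_u|$. This proves (a) and (b); for the bound on $Y$, note that $G_0(\theta,\theta)=O(\ell)$ on the support of $v'$.

By (\ref{G3}) and Taylor's formula, $\mathsf k$ and $\mathsf b$ are within $C\ell^{2-k}$ in $L^1$ of elements of $\mathcal F\otimes\mathcal F$ and $\mathcal F$. (Take zero on the $m$ central arcs, and subtract the means afterwards.) Since $\dim\mathcal F$, $\|\mathsf k\|_1$ and $\|\mathsf b\|_1$ are $O(\ell^2)$, replacing each $u\in\mathcal F$ by $Av_u$ adds an error $\negl$. As $\int h\,Av_u$ is an affine function of $Y(h)$, we obtain $\cP$ and the first bound in (\ref{DP}).

Apply this bound to $h=v\in\cV$, for which $Y(v)=v+Y(0)$ and $\osc v\le C\ell^5|v|$. The quadratic part of $|v|^2-2\cP(v)$ is then
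\[
\|v\|^2-Q_{G_P}(v,v)+O(\ell^{12-k})|v|^2,
\]
which is comparable to $|v|^2$ by (\ref{G0}). The linear part of $D(v)$ is $O(\ell^6|v|)$ and $|Y(0)|=O(\ell^6)$. The remaining assertions follow.
\end{proof}

\subsection*{The change of variables.}
For $v\in\cV$, let $S(\theta)=\theta+2\pi v(\theta)/n$ and $T=S^{-1}$. Applying $T$ to all particles turns $h$ into $h^v=h\circ S+v$. Near $\theta_p$ the map $T$ is the translation by $t_p(v)/n$, where $t_p(v)=-2\pi v(\theta_p)$. Here we take the representative of $v$ with zero mean, so that $t(v)$ is linear in $v$. Let $\mathcal J_v$ be the ratio of the densities of the circular ensemble at the moved and the original configurations, multiplied by the Jacobian $\prod_jT'(\vartheta_j)$.

\begin{lemma}\label{transport}
If $\osc h$, $|t|$ and $|v|$ are bounded by a fixed power of $\ell$, then
\begin{equation}\label{cm}
U_{t+t(v)}(h^v)+\log\mathcal J_v=U_t(h)-a(Y(h),v)-\tfrac12|v|^2+\negl,\qquad Y(h^v)=Y(h)+v+\negl.
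\end{equation}
\end{lemma}
\begin{proof}
Put $\varphi=2\pi v/n$. By Lemma \ref{space}(a), $\|\varphi^{(j+1)}\|_1\le\epsilon_1s^{1-j}$ for $j=0,1,2$, with $\epsilon_1=\negl$. In particular $|S'-1|\le\epsilon_1$. For the function $u$ associated with $\tilde v\in\cV$ in Lemma \ref{space}(b), we have $\|(u\circ T)T'-u\|_1=\negl|\tilde v|$. Hence
\begin{equation}\label{hS}
a(h\circ S,\tilde v)=a(h,\tilde v)+\negl|\tilde v|,
\end{equation}
which gives the formula for $Y(h^v)$.

Let $E_T(\theta,\theta')=\log|(e^{iT\theta}-e^{iT\theta'})/(e^{i\theta}-e^{i\theta'})|$. The map $T$ pushes $n\,d\theta/2\pi$ forward to $n\,d\theta/2\pi+dv$. Splitting the particles into $dh$ and the background, we obtain the exact identity
\[
\log\mathcal J_v=-\langle h\circ S,v\rangle-\tfrac12\|v\|^2+U_{E_T}(h)+\big(1-\tfrac\beta2\big)\frac n{2\pi}\int\log T'\,d\theta.
\]
The last term is $O(n\int\varphi'^2)=\negl$, and the variation of $\log T'$ is $O(\epsilon_1)$. Further, $\|\partial_\theta\partial_{\theta'}E_T\|_1=\|\partial_\theta\partial_{\theta'}E_S\|_1$. Let $\mathsf q$ be the divided difference of $\varphi$. For $|\theta-\theta'|>s$,
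\[
|\partial_\theta\partial_{\theta'}E_S|\le C\big(|\varphi'(\theta)|+|\varphi'(\theta')|+|\mathsf q|\big)|\theta-\theta'|^{-2},
\]
and the integral of this is $O(\|\varphi'\|_1/s)=O(\epsilon_1)$. For $|\theta-\theta'|\le s$, the kernel $E_S$ is $\log(1+\mathsf q)$ plus a function with mixed derivative $O(\epsilon_1)$. The logarithm contributes at most $Cs(\|\varphi'''\|_1+\sup|\varphi''|\,\|\varphi''\|_1)=O(\epsilon_1)$. Integration by parts gives $U_{E_T}(h)=\negl$.

Put $t'=t+t(v)$ and expand
\[
U_{t'}(h^v)=U_{t'}(h\circ S)+Q_{G_{t'}}(h\circ S,v)+\tfrac12Q_{G_{t'}}(v,v)+\big(1-\tfrac\beta2\big)\int G_{t'}(\theta,\theta)\,dv.
\]
We have $U_{t'}(h\circ S)-U_t(h)=U_E(h)$, where $E=G_{t'}(T\cdot,T\cdot)-G_t$. Since $T$ translates the old centers to the new ones, $E$ vanishes for $d,d'<s/4$. Elsewhere, (\ref{G1}) and $T'=1+O(\epsilon_1)$ give
\[
|\partial_\theta\partial_{\theta'}E|\le\frac{C\epsilon_1}{dd'}\Big(\frac{\min(d,d')}{\max(d,d')}\Big)^\delta,\qquad\Big|\frac d{d\theta}E(\theta,\theta)\Big|\le\frac{C\epsilon_1}d.
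\]
Both $L^1$-norms are $O(\ell\epsilon_1)$, so $U_E(h)=\negl$.

In the other three terms, $t'$ can be replaced by $0$ with an error $\negl$. For the two terms with $Q$, apply (\ref{K}) in each window to $v$ and to $v(\cdot+t_p'/n)-v$. For the last one, use that $v'=0$ within $s/2$ of the $\theta_p$. Adding up and using (\ref{hS}), we arrive at (\ref{cm}).
\end{proof}

\subsection*{Two Gaussian averages.}
Let $h=h_n$, $w=\prod_pw_\ell(\alpha_p)$, and let $\mathfrak g$ be the centered Gaussian density on $\cV$ with covariance $\ell^{-2k}$. Note that $\mathfrak g\le e^{\ell^3}$. Introduce
\[
\mathfrak p_t(v)=w^{-1}\E\big[e^{U_t}\mathfrak g(Y-v)\big],\qquad M(v)=(2\pi)^{\dim\cV/2}\,\mathfrak p_{-t(v)}(0).
\]
By Lemmas \ref{apriori} and \ref{factor}, $0\le M\le e^{C\ell^5}$ wherever $|t(v)|\le\Lambda$. The function $M$ depends only on the projection of $v$ onto $\mathcal E=(\ker t(\cdot))^\perp$, and $\dim\mathcal E\le m$.

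Let $|v|,|\tilde v|\le\ell^{20}$. In the expectation defining $\mathfrak p_{-t(\tilde v)}(v)$, substitute $h^v$ for $h$. By Lemma \ref{apriori}(ii), configurations with oscillation above $\ell^{100}/2$ contribute $O(e^{-\ell^{100}})$ to any $\mathfrak p_t$. For $\osc h\le\ell^{100}$, formulas (\ref{cm}) turn the integrand into
\[
e^{U_{-t(v+\tilde v)}}\,\mathfrak g(Y)\,e^{-a(Y,v)-|v|^2/2}\,(1+\negl).
\]
The region $|Y|>\ell^{100-k}$ contributes $O(e^{-\ell^{100}})$ because of the factor $\mathfrak g$, and outside it $|a(Y,v)|\le\ell^{120-k}$. Consequently,
\begin{equation}\label{density}
\mathfrak p_{-t(\tilde v)}(v)\,dv=\big(1+O(\ell^{120-k})\big)M(v+\tilde v)\,\cN(dv)+O(e^{-\ell^{100}})\,dv.
\end{equation}

Integrate this over $|v|\le\ell^{20}$. The mass of $\mathfrak p_t$ outside this ball is $\negl$, by Lemmas \ref{apriori}(ii) and \ref{space}(b). Its total mass is $1+\negl$, by Lemma \ref{factor}. Hence
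\[
\int_{|v|\le\ell^{20}}M(v+\tilde v)\,\cN(dv)=1+O(\ell^{120-k})\qquad(|\tilde v|\le\ell^{20}).
\]
In particular, the integrals of $M$ over the unit balls of $\mathcal E$ centered at such $\tilde v$ are bounded. From now on we redefine $M$ to be $1$ where the projection onto $\mathcal E$ has norm greater than $\ell^{19}$. Then $M$ has bounded integrals over all unit balls of $\mathcal E$ and, by the Gaussian tail bound,
\begin{equation}\label{first}
\int M(v+\tilde v)\,\cN(dv)=1+O(\ell^{120-k})\qquad(|\tilde v|\le\ell^{18}).
\end{equation}

Next, consider
\[
X=w\int_{|v|\le\ell^{18}}e^{\cP(v)}\mathfrak p_0(v)\,dv=\E\Big[e^{U_0}\int_{|v|\le\ell^{18}}e^{\cP(v)}\mathfrak g(Y-v)\,dv\Big].
\]
Here $|\cP(v)|\le C\ell^{36}$. So the regions $\osc h>\ell^{20}$ and $|Y-v|>\ell^{20-k}$ contribute $O(e^{-\ell^{38}})$. Outside them $\cP(v)=D(h)+O(\ell^{42-k})$, by (\ref{DP}). The remaining integral of $\mathfrak g$ is at most $1$, and it equals $1+\negl$ if $\osc h\le\ell^4$. Since $U_0+D=U$, Lemma \ref{apriori}(ii) gives $X=(1+O(\ell^{42-k}))\,\E e^{U}$.

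On the other hand, $X$ can be computed from (\ref{density}) with $\tilde v=0$. The number $\mathcal Z=\int e^{\cP}d\cN$ is at least $e^{-C\ell^{12}}$, and $\cN_1(|v|>\ell^{18})\le e^{-c\ell^{36}}$. Thus
\begin{equation}\label{second}
\E e^{U(h_n)}=w\,\mathcal Z\,\big(1+O(\ell^{120-k})\big)\Big(\int M\,d\cN_1+\negl\Big).
\end{equation}

\subsection*{Continuation in the covariance.}
Let $b$ and $\Sigma$ be the mean and the covariance of the projection of $\cN_1$ onto $\mathcal E$. By Lemma \ref{space}(c), $|b|\le C\ell^6$ and $c_0\le\Sigma\le1/c_0$, with $c_0$ independent of $k$. Denote by $\mathfrak n_\Sigma$ the centered Gaussian density on $\mathcal E$ with covariance $\Sigma$, and put
\[
\Upsilon(z)=\int_{\mathcal E}\big(M(b+y)-1\big)\,\mathfrak n_{\Sigma+z}(y)\,dy.
\]
Since $M$ has bounded integrals over unit balls, $\Upsilon$ is holomorphic and bounded uniformly in $n$ in the rectangle $-c_0/2<\Re z<3$, $|\Im z|<1$. For $z\in[1,2]$ we have $\mathfrak n_{\Sigma+z}=\mathfrak n_1*\mathfrak n_{\Sigma+z-1}$, so $\Upsilon(z)=O(\ell^{120-k})$ by (\ref{first}). The two-constants theorem gives $\Upsilon(0)=O(\ell^{-c_1(k-120)})$, where $c_1>0$ depends only on $c_0$.

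Now $\Upsilon(0)=\int M\,d\cN_1-1$. Choosing $k$ large, we get from (\ref{second})
\begin{equation}\label{gasfinal}
\E e^{U(h_n)}=\mathcal Z\,\big(1+O(\ell^{-2})\big)\prod_pw_\ell(\alpha_p).
\end{equation}

\subsection*{Completing the proof of Proposition \ref{compare}.}
For the Gaussian field, use the shift $\hh\mapsto\hh+v$. It adds $v^*=e^{-|\partial|/n}v$ to $\hh_n$, and $\log\mathcal J_v=-\langle\hh,v\rangle-\frac12\|v\|^2$. Let $|v|\le\ell^{20}$. By Lemma \ref{space}(a), the quantities $\|v-v^*\|$, $\osc(v-v^*)$ and $n^{-1}\sup|(v-v^*)'|$ are $\negl$. So $v^*$ can be replaced by $v$ in $U_0$ and in $Y$, in view of (\ref{K}), (\ref{G1}) and Lemma \ref{space}(b). Also,
\[
\langle\hh,v\rangle-\langle\hh_n,v\rangle=\langle\hh,v-v^*\rangle=\negl
\]
outside an event of probability $e^{-\ell^{300}}$, both before and after the shift. This event can be discarded by the last bound of Lemma \ref{apriori}.

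Thus (\ref{cm}) holds for $\hh_n$ with $t$ and $t(v)$ replaced by zero. The derivation of (\ref{first}) and (\ref{second}) applies with a constant $M$. It yields (\ref{gasfinal}) for $\hh_n$, with $\mathfrak w_\ell$ in place of $w_\ell$ and with the same $\mathcal Z$. Setting $c^{(\ell)}=\log(w_\ell/\mathfrak w_\ell)$, we obtain
\[
\log\E e^{U(h_n)}-\log\E e^{U(\hh_n)}=\sum_pc^{(\ell)}(\alpha_p)+O(\ell^{-2})\qquad(2^\ell\le n\le2^{\ell+1}).
\]
Given $\alpha$, take any domain of our class with a single vertex, of angle $\pi\alpha$. The value $n=2^{\ell+1}$ belongs to two consecutive ranges, so $c^{(\ell+1)}(\alpha)-c^{(\ell)}(\alpha)=O(\ell^{-2})$. Hence $c^{(\ell)}(\alpha)$ has a limit $c_\beta(\alpha)$.\qed

\section{From equipotentials to the determinant}\label{equi}
It remains to find the asymptotics of (\ref{gauss}) up to $o(1)$. Its logarithmic terms were computed in \cite{JV} from the Grunsky coefficients; here we work with the Dirichlet integrals directly.

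\subsection*{Dirichlet integrals for equipotentials.}
Put $r_p=a_pn^{-\gamma_p}$. By (\ref{lehman}), this is asymptotically the distance from $x_p$ to $\partial P_n$. Let $u$ be harmonic in $\overline{\mathbb C}\setminus\overline P$ and smooth up to the sides, and assume that it has differentiable expansions
\[
u=\Re\big(\lambda_p\log(x-x_p)\big)+{\rm const}+O(|x-x_p|^\delta).
\]
Extend $u$ to $P$ as the harmonic function with the same boundary values and at most logarithmic growth. Near $x_p$ the extension is $\Re\lambda_p\log|x-x_p|$ plus an affine function of $\arg(x-x_p)$, up to a remainder of the same kind. This follows from a power barrier and Schauder estimates on dyadic annuli. The same reasoning shows that the harmonic extension of $f$ is admissible, with $\lambda_p=0$.

Let $u_n$ equal $u$ outside $P_n$ and be harmonic in $P_n$. Let $e_p\log(1/\epsilon)$ be the divergent part of $\int_P|\nabla u|^2$ at $x_p$.

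\begin{lemma}\label{energy}
There are numbers $c(\alpha,\lambda)$ such that
\[
\int_{P_n}|\nabla u_n|^2=\mathscr H\!\!\int_P|\nabla u|^2+\sum_p\Big[e_p\log\frac1{r_p}+c(\alpha_p,\lambda_p)\Big]+o(1).
\]
The analogous formula holds for the integrals over the exteriors of $P_n$ and $P$.
\end{lemma}
\begin{proof}
Let $u^{(p)}$ be the value of $u$ on the exterior bisector at the distance $r_p$ from $x_p$, and put
\[
\tilde u=u-\sum_p\chi(2|x-x_p|/r_p)\,(u-u^{(p)}).
\]
Then $\tilde u\in H^1(P_n)$ has the same boundary values as $u_n$, so
\begin{equation}\label{projection}
\int_{P_n}|\nabla u_n|^2=\int_{P_n}|\nabla\tilde u|^2-\|\Delta\tilde u\|_*^2,
\end{equation}
where $\|\cdot\|_*$ is dual to the Dirichlet norm on $H_0^1(P_n)$. After the dilation $x\mapsto(x-x_p)/r_p$ and a rotation, $P_n$ converges to the complement of $\{\zeta^{\gamma_p}:\Re\zeta\ge1\}$ and $P$ converges to a sector. The function $\tilde u-u^{(p)}$ converges to a function determined by $\alpha_p,\lambda_p$, with locally bounded gradients converging almost everywhere.

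Outside $P$ we have $|\nabla(u\circ\phi)|\le C/\min_p|z-z_p|$. So the part of the layer $1<|z|<e^{1/n}$ where $d(\arg z)>R/n$ carries the energy $O(1/R)$. Letting $n\to\infty$ and then $R\to\infty$, we see that the first term on the right of (\ref{projection}) has the asserted form. This also proves the exterior formula.

The measure $\Delta\tilde u$ has an area density in the disks of radius $r_p/2$ and a line density on $\partial P$; both converge boundedly on compact sets after the dilation. The line part is $O(1/d)\,d\theta$ in the parametrization by $\phi$. For $g\in H_0^1(P_n)$, integration across the layer gives $\int_{\mathbb T}|g\circ\phi|^2d\theta\le Cn^{-1}\int|\nabla g|^2$. Hence the part of $\Delta\tilde u$ with $d>R/n$ has $\|\cdot\|_*$-norm $O(R^{-1/2})$, uniformly in $n$.

The squared norm of the remaining part is its double integral against the Green function of $P_n$. Near one vertex, the dilated Green functions converge by Carath\'eodory's kernel theorem and have a common logarithmic majorant. Between different vertices they tend to zero by Beurling's estimate. So, for fixed $R$, this squared norm tends to a sum over $p$ of numbers depending only on $\alpha_p,\lambda_p,R$. It remains to let $R\to\infty$.
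\end{proof}

\subsection*{Completing the proof of Theorem \ref{main}.}
Note that $\log(1/r_p)=\gamma_p\log(na_p^{-1/\gamma_p})$. For $u=V$ we have $\lambda_p=(1-\beta/2)(1-1/\gamma_p)$, and the interior and exterior coefficients $e_p$ add up to $2\pi\lambda_p^2$. So the second term of (\ref{gauss}) produces the last integral in (\ref{mainformula}) and the second summand of $\mathscr A_\beta$.

The exterior integral in $I(P_n)$ is covered by Lemma \ref{energy} with $u=\sigma$, the coefficient being $\pi(1-\alpha_p)^2/\gamma_p$. To treat the interior one, let $F_n$ be a Riemann map onto $P_n$ with $F_n(0)=F(0)=:x_0$. Take
\[
u=\arg\frac{z\phi'(z)}{\phi(z)-x_0},\qquad z=\phi^{-1}(x).
\]
On $\partial P_n$ this is the angle between the outward normal and $x-x_0$. Hence, up to a constant,
\[
\arg F_n'\circ F_n^{-1}=u_n+q_n\quad\text{in }P_n,\qquad q_n=\arg\frac{x-x_0}{F_n^{-1}(x)}.
\]
The left-hand side has the same Dirichlet integral as $\log|(F_n^{-1})'|$. The function $q_n$ is conjugate to the harmonic extension of $\log|x-x_0|$ from $\partial P_n$. So Green's formula gives
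\begin{gather*}
\int_{P_n}\nabla u_n\cdot\nabla q_n=-\oint_{\partial P_n}u\,d\log|x-x_0|,\\
\int_{P_n}|\nabla q_n|^2=\oint_{\partial P_n}\log|x-x_0|\,d\arg(x-x_0)-2\pi\log|F_n'(0)|.
\end{gather*}
The same three identities hold for $P$ and $F$. Indeed, the interior and exterior determinations of the angle have the same jumps $\pi(1-\alpha_p)$, the function $u$ is bounded, and $|\nabla q|=O(|x-x_p|^{\delta-1})$. The right-hand sides of the last two converge to their counterparts for $P$, by dominated convergence and the kernel theorem.

Thus only $\int|\nabla u_n|^2$ diverges, and Lemma \ref{energy} applies to it with $e_p=\pi(1-\alpha_p)^2/\alpha_p$. Since $1/\alpha_p+1/\gamma_p=2/(\alpha_p\gamma_p)$, we get
\[
I(P_n)=I(P)+\sum_p\Big[\frac{2(1-\alpha_p)^2}{\alpha_p}\log\frac n{a_p^{1/\gamma_p}}+c(\alpha_p)\Big]+o(1).
\]
Together with (\ref{reduction}), (\ref{gauss}) and Proposition \ref{compare}, this proves (\ref{mainformula}).\qed

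\subsection*{Straight sides: proof of Theorem \ref{poly}.}
Put $b_p=1-\alpha_p$, so that $\sum_pb_p=2$, and let $\zeta_p=F^{-1}(x_p)$. The Schwarz-Christoffel formulas read
\[
F'(\zeta)=F'(0)\prod_p(1-\zeta/\zeta_p)^{-b_p},\qquad\phi'(z)=\prod_p(1-z_p/z)^{b_p}.
\]
Write $\simeq$ for equality up to a sum $\sum_pc(\alpha_p)$ with a universal function $c$. The Aurell-Salomonson formula \cite{AS}, proved for all Euclidean polygons in \cite{Ka}, Section 7, takes in the disk the form
\begin{equation}\label{AS}
-12\log\det\Delta_{D,P}\simeq\sum_p\Big(\frac1{\alpha_p}-\alpha_p\Big)\log|F'(0)|-\sum_{p\ne q}\frac{b_pb_q}{\alpha_p}\log|\zeta_p-\zeta_q|.
\end{equation}
This is the only place where we use \cite{Ka}.

The integral of $\pi^{-1}|F''/F'|^2$ over the disk with the $\epsilon_p$-neighborhoods of the $\zeta_p$ removed equals
\[
\sum_pb_p^2\Big(\log\frac1{\epsilon_p}+{\rm const}\Big)-\sum_{p\ne q}b_pb_q\log|\zeta_p-\zeta_q|+o(1).
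\]
The Euclidean cut-off $\epsilon$ corresponds to $\epsilon\sim\alpha_p^{-1}\epsilon_p^{\alpha_p}|F'(0)|\prod_{q\ne p}|\zeta_p-\zeta_q|^{-b_q}$. Using $b_p^2/\alpha_p+b_p=b_p/\alpha_p$ and $4+\sum_pb_p^2/\alpha_p=\sum_p(1/\alpha_p-\alpha_p)$, we find from (\ref{AS}) that
\[
\frac1\pi\,\mathscr H\!\!\int_P|\nabla\sigma|^2+4\log|F'(0)|\simeq-12\log\det\Delta_{D,P}.
\]
The same computation for $\phi$ gives
\[
\frac1\pi\,\mathscr H\!\!\int_{\mathbb C\setminus P}|\nabla\sigma|^2\simeq\sum_p\frac{b_p^2}{\gamma_p}\log a_p-\sum_{p\ne q}b_pb_q\log|z_p-z_q|,\qquad a_p=\frac1{\gamma_p}\prod_{q\ne p}|z_p-z_q|^{b_q}.
\]
Therefore
\[
\frac{I(P)}{24}-\sum_p\frac{b_p^2}{12\alpha_p\gamma_p}\log a_p\simeq-\frac12\log\det\Delta_{D,P}-\sum_{p\ne q}\frac{b_pb_q}{24\alpha_p}\log|z_p-z_q|.
\]
Substituting this and the expression for $a_p$ into (\ref{mainformula}) completes the proof.\qed

\end{document}
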